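\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trd}{tr.deg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\kx}{k[{\bf x}]}
\newcommand{\kb}{\bar{\kappa}}
\newcommand{\sm}{\setminus}
\newcommand{\nd}{\noindent}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title{Hilbert's fourteenth problem for arbitrary groups of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
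\maketitle

\begin{abstract}
Let $k$ be a field of characteristic zero, $G$ any group of automorphisms of $k[x_1,\ldots,x_n]$, and $r$ the transcendence degree of the invariant ring. Hilbert's fourteenth problem asks whether this ring is finitely generated. We show that a counterexample with given $(n,r)$ exists if and only if $n\ge5$ and $3\le r\le n-1$. In particular, every group of automorphisms in four variables, algebraic or not, has a finitely generated invariant ring. The proof rests on a finiteness criterion in transcendence degree three, stated in terms of periods of $3$-forms. The criterion holds in any number of variables.
\end{abstract}

\section{Introduction and main results}

Let $k$ be a field of characteristic zero, and $\kx=k[x_1,\ldots,x_n]$ a polynomial ring. For a domain $R$, we write $Q(R)$ for its field of fractions, and $R_c:=R[1/c]$. Hilbert's fourteenth problem concerns the finite generation of $L\cap\kx$ for fields $k\subset L\subset Q(\kx)$. Its invariant-theoretic case is the following.

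\begin{prob}\label{prob}
Let $G$ be a subgroup of $\Aut_k\kx$. Is $\kx^G$ finitely generated over $k$?
\end{prob}

Set $r:=\trd_k\kx^G$. Zariski~\cite{Zariski} proved that $L\cap\kx$ is finitely generated whenever $\trd_kL\le2$, so the answer is yes for $r\le2$. It is also yes for $r=n$, because $G$ is then finite~\cite{Noether}. These two results cover $n\le3$. After the counterexamples of Nagata~\cite{Nagata} and Roberts~\cite{Roberts}, Daigle and Freudenburg~\cite{DF5} found one with $(n,r)=(5,4)$. For recent work on linear actions, see Tevelev~\cite{Tevelev}.

For general fields $L$, Kuroda found counterexamples in three variables~\cite{Kuroda3}, even with $[Q(\kx):L]=2$~\cite{Kuroda}. He points out in~\cite{Kuroda} that no counterexample to Problem~\ref{prob} was known with $n=4$ or with $r=3$. The closest positive results in the literature concern special actions of the additive group in four variables. Finite generation holds for triangular actions~\cite{DF4}, and more generally for actions fixing a variable, by Bhatwadekar and Daigle~\cite{BD}; see also Kaliman~\cite{Kaliman}.

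We determine all the pairs $(n,r)$ for which a counterexample exists.

\begin{thm}\label{thm:main}
There exists a subgroup $G$ of $\Aut_k\kx$ such that $\kx^G$ has transcendence degree $r$ and is not finitely generated if and only if $n\ge5$ and $3\le r\le n-1$. In particular, $k[x_1,x_2,x_3,x_4]^G$ is finitely generated for every group $G$ of $k$-automorphisms.
\end{thm}

It is not enough to treat algebraic groups. For example, the automorphism
\begin{equation}\label{eq:twist}
(x_2,\ \tau x_2-x_1,\ x_4,\ \tau x_4-x_3),\quad\text{where }\tau:=x_1x_4-x_2x_3,
\end{equation}
has three independent invariants, but its iterates have unbounded degree.

In any number of variables, we obtain the following extension of Zariski's theorem. Put $B:=\C[x_1,\ldots,x_n]$ and $X:=\C^n$. Recall that every subalgebra $A$ of $B$ has a finitely generated localization $A_c\ne0$. Hence we may speak of very general points of $\Spec A$.

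\begin{thm}\label{thm:fibre}
Let $A=L\cap B$, where $L=Q(A)$ has transcendence degree three over $\C$. Assume that a very general fibre $\Phi$ of $X\to\Spec A$ is connected, that $H^1(\Phi,\C)=0$, and that $H^2(\Phi,\C)$ is spanned by classes of algebraic divisors. Then $A$ is finitely generated.
\end{thm}

For instance, a connected linear algebraic group without nontrivial characters has finitely generated invariants on $\C^n$ whenever $r\le3$ (cf.\ \S6.2).

Both theorems come from one criterion. Let $A\subset B$ be a $\C$-subalgebra of transcendence degree three which is {\it factorially closed}, i.e., contains all factors of its nonzero elements. Then $A$ is factorial. Its prime elements define divisorial valuations of $K:=Q(A)$, since these valuations are restrictions of divisorial ones. Hence there is a smooth threefold $U$ with function field $K$ whose prime divisors correspond exactly to the primes of $A$. It is unique up to subsets of codimension two. For $\tau\in A$, consider the following conditions:

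\smallskip

\nd $(\dag)$ Either $\tau$ is constant, or the components of a very general fibre of $\tau:U\to\C$ have logarithmic Kodaira dimension $\kb=-\infty$.

\smallskip

\nd $(\ddag)$ Each point of $\C$ lies in an open disc $\Delta$ such that every regular algebraic $3$-form on $U$ has class zero in $H^3(\tau^{-1}(\Delta),\C)$.

\begin{thm}\label{thm:key}
If some $\tau\in A$ satisfies $(\dag)$ and $(\ddag)$, then $A$ is finitely generated.
\end{thm}

For constant $\tau$, the hypothesis says that all regular $3$-forms on $U$ are exact. This suffices for Theorem~\ref{thm:fibre}, but it fails for the invariants of (\ref{eq:twist}) (cf.\ \S6.3). Such automorphisms are handled by the next theorem.

\begin{thm}\label{thm:twist}
Assume that $n=4$. Let $\tK=K(t)$ be a quadratic extension of $K$ with $\tau:=t+t^{-1}\in A\sm\C$. Suppose that $B\otimes_A\tK=\tK[u,u^{-1}]$, and that $\sigma(u)=tu$ for some $\sigma\in\Aut_AB$. Then $\tau$ satisfies $(\dag)$ and $(\ddag)$.
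\end{thm}

Theorem~\ref{thm:key} is proved in Sections~\ref{sect:fib} and~\ref{sect:per}, and Theorems~\ref{thm:fibre} and~\ref{thm:twist} in Section~\ref{sect:exact}. The two halves of Theorem~\ref{thm:main} are proved in Section~\ref{sect:four} and \S6.1. Our use of logarithmic Kodaira dimension and minimal models follows the approach of Miyanishi and Tsunoda to open surfaces~\cite{Miyanishi,MT}. Section~\ref{sect:per} adapts the ideas behind approximate roots~\cite{AM} and Bloch's semiregularity~\cite{Bloch}.

\section{Fibrations of the quotient}\label{sect:fib}

In Sections~\ref{sect:fib}--\ref{sect:exact}, we keep $A$, $K$ and $U$ as above, and write $f:X\dashrightarrow U$ for the natural map. A prime element of $B$ either lies in $A$ or divides no nonzero element of $A$. Hence $f$ is defined in codimension one. Each prime divisor of $U$ pulls back to a prime divisor with multiplicity one, and all other prime divisors of $X$ dominate $U$.

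A rational section of $(\Omega^1)^{\otimes m}$, where $m\ge1$, is {\it logarithmic} if it lies in $\Omega^1(\log E)^{\otimes m}$ at the generic point of each prime divisor $E$ of each smooth birational model. This property is preserved by products, by pull-back, and by descent along finite field extensions. A smooth variety has $\kb=-\infty$ if and only if it has no nonzero regular logarithmic pluricanonical form. We use two facts.

\smallskip

\nd (a) There is no nonzero regular logarithmic tensor on $X$, because $\Omega^1_{\PP^n}(\log H)\simeq\OO(-1)^n$ for a hyperplane $H$. Hence there is none on $U$, and $\kb(U)=-\infty$.

\nd (b) Let $Y$ be a smooth variety with $\dim Y\le3$ and $\kb(Y)=-\infty$, and $q$ a nonconstant unit on $Y$. Then the components of a very general fibre of $q$ have $\kb=-\infty$. This is a case of logarithmic subadditivity, known in relative dimension at most three~\cite[Cor.~1.3]{Hashizume}.

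\begin{prop}\label{prop:mmp}
Assume $(\dag)$. There is a finitely generated, factorially closed subalgebra $R\ni\tau$ of $A$, of transcendence degree $d\le2$, such that the following hold for $\kappa:=Q(R)$.

\nd{\rm (i)} $A_c$ is finitely generated for some $0\ne c\in R$.

\nd{\rm (ii)} $A\otimes_R\kappa=\OO(W_\kappa\sm D_\kappa)$ for a geometrically integral projective plt pair $(W_\kappa,D_\kappa)$ over $\kappa$. Here $D_\kappa$ is an ample prime divisor, and $-(K_{W_\kappa}+D_\kappa)\sim_\Q aD_\kappa$ with $a>0$.
\end{prop}

\begin{proof}
Consider algebraically independent sequences $p=(p_1,\ldots,p_d)$ in $A$ such that the components of a very general fibre of $p:U\to\C^d$ have $\kb=-\infty$. Start from $(\tau)$, or from the empty sequence if $\tau$ is constant, and extend it to a maximal such sequence. Then $d\le2$. Let $R$ be the set of elements of $A$ algebraic over $\C(p)$.

Take a smooth compactification of $U$, with reduced simple normal crossing boundary, on which $p$ extends to a morphism to $\PP^d$. Run the log minimal model program over $\PP^d$. By log abundance in dimension at most three, it ends with a $\Q$-factorial dlt pair $(W,D)$ and a Mori fibre space $g:W\to T$ (see~\cite{FA,KMM}). Thus $-(K_W+D)$ is $g$-ample and $\rho(W/T)=1$. The prime divisors of $W\sm D$ are those of $U$ which were not contracted.

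We claim that $0\ne q\in A$ lies in $R$ if no component of its divisor on $W\sm D$ dominates $T$. Let $Y$ be a component of a very general fibre of $p$ in $U\sm\{q=0\}$, and $W_Y$ the corresponding subvariety of $W$. A regular logarithmic $m$-canonical form on $Y$ gives a section of $m(K_W+D)|_{W_Y}$ over a dense open subset of $g(W_Y)$. Such a section is zero, so $\kb(Y)=-\infty$. If $q\notin R$, then (b) allows us to append $q$ to the sequence, a contradiction.

Apply the claim to the coprime numerator and denominator of an element of $\C(T)$. Since $\C(T)$ is algebraically closed in $K$, we get $\C(T)=\kappa$. The claim now shows that $R$ is factorially closed and contains every contracted prime of $A$. By Zariski's theorem, $R$ is finitely generated.

Let $(W_\kappa,D_\kappa)$ be the generic fibre of $g$. Comparing prime divisors, we get $A\otimes_R\kappa=\OO(W_\kappa\sm D_\kappa)$. Hence $D_\kappa\ne0$, and $D$ is $g$-ample. Two components of $D_\kappa$ would be $\Q$-linearly proportional. They would give a unit of $A\otimes_R\kappa$ outside $\kappa$, which is impossible. So $D_\kappa$ is prime, and (ii) follows. For suitable $c\in R$, the ring $A_c$ is the coordinate ring of the affine variety $g^{-1}(\Spec R_c)\sm D$. This proves (i).
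\end{proof}

If $d=0$, then $A$ is finitely generated. Assume for the moment that $d=1$. Then $R=\C[p]$ for some $p$, since a normal one-dimensional subalgebra of $B$ is a polynomial ring~\cite{Zaks}. We study $A$ near $p=0$. For $N\ge1$, set
$$
s:=p^{1/N},\quad O_N:=\C[s]_{(s)}\quad\text{and}\quad A_N:=A\otimes_RO_N .
$$
Since $A_N/sA_N=A/pA$ is a domain, the $s$-adic order is a divisorial valuation $v$, and $A_N=\{h\in A_N[1/s]\mid v(h)\ge0\}$.

A {\it good model} is a $\mu_N$-stable, finitely generated $O_N$-subalgebra $S$ of $A_N$ such that $S[1/s]=A_N[1/s]$, and $S/sS$ is a normal domain with at most Du Val singularities.

\begin{lem}\label{lem:good}
For some $N$, there is a good model on which the centre of $v$ is not a closed point.
\end{lem}

\begin{proof}
First we construct a good model. Set $\mathcal R:=\bigoplus_{m\ge0}H^0(W_\kappa,mD_\kappa)\nu^m$. Then $\nu$ is prime and $\mathcal R_\nu=(A\otimes_R\kappa)[\nu^{\pm1}]$, so $\mathcal R$ is factorial. The pair $(\Spec\mathcal R,\{\nu=0\})$ is a finite cover, \'etale in codimension one, of an affine cone over $(W_\kappa,D_\kappa)$. Hence it is plt by~\cite[Lem.~3.1]{Kollar} and~\cite[Prop.~5.20]{KM}. Thus $\mathcal R$ is Cohen--Macaulay, and so Gorenstein. By adjunction, $\mathcal G:=\mathcal R/\nu\mathcal R$ is Gorenstein and klt, i.e., it has at most Du Val singularities. Over $\bar\kappa$, such a graded ring is the section ring of a $\Q$-divisor on $\PP^1$ with at most three fractional points. Therefore $\mathcal G$ is a $\kappa$-form of a graded $\C$-algebra $\mathcal G_0$.

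Let $H$ be the linear algebraic group of graded automorphisms of $\mathcal G_0$. The map $H^1(\C((p)),H)\to H^1(\C((p)),H/H^0)$ is bijective~\cite[III, \S2.4]{Serre}, and each component of $H$ contains an element of finite order. Hence, for some $N$, we have $\mathcal G\otimes_\kappa\C((s))=\mathcal G_0\otimes\C((s))$ with $\mathcal G_0$ stable under $\mu_N$. Intersect $\mathcal G_0\otimes\C[[s]]$ with $\mathcal G\otimes_\kappa\C(s)$. We get a $\mu_N$-stable graded $O_N$-algebra $\Lambda$ which is a lattice in each degree, and $\Lambda/s\Lambda=\mathcal G_0$.

Choose homogeneous generators of $\Lambda$, of degrees $d_i>0$, which are eigenvectors of $\mu_N$. Lift them to eigenvectors $y_i\in A_N[1/s]$, and set $S:=O_N[\{s^{bd_i}y_i\}]$ for a large integer $b$. Then $S\subset A_N$ and $S[1/s]=A_N[1/s]$. The $y_i$ satisfy the defining relations of $\Lambda$ up to terms of lower weighted degree. Hence $S/sS$ is a quotient of $\mathcal G_0$. As it has dimension two, it equals $\mathcal G_0$. Thus $S$ is good.

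Now let $S$ be a good model on which the centre of $v$ is a closed point $y$. Then $y$ is fixed by $\mu_N$. Suppose that $S/sS$ is singular at $y$. The action on this quotient singularity lifts to a linearizable finite group action on its smooth cover, so it preserves a standard grading. Reducing the equation of $S$ order by order in $s$, equivariantly, we can write
$$
\widehat S_y=\C[[s,z_1,z_2,z_3]]\Big/\Bigl(\phi(z)+\sum_jt_j(s)m_j(z)\Bigr),\qquad t_j(0)=0.
$$
Here the $z_i$ are eigenvectors with positive integer weights, $\phi$ is a weighted homogeneous Du Val equation, and the monomials $m_j$ form a basis of its Milnor algebra. In particular, $\wt m_j<\wt\phi$. Let $\lambda$ be the least of the numbers
$$
v(z_i)/\wt z_i\quad\text{and}\quad\ord t_j/(\wt\phi-\wt m_j).
$$
It is positive, and finite since $v$ is divisorial. Replacing $N$ by a multiple, we may assume that $\lambda\in\Z$.

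Give $s$ degree one and $z_i$ degree $\lambda\wt z_i$. For large $b$, let $I\subset S$ be the $\mathfrak m_y$-primary ideal defined by the monomials of degree at least $b$. Then $S':=S[I/s^b]$ is $\mu_N$-stable and lies in $A_N$. The ring $S'/sS'$ is killed by $I$, so we may compute it after completing $S$ at $y$. It is generated by $z_i':=z_i/s^{\lambda\wt z_i}$, with the relation
$$
\phi(z')+\sum_j\bar t_jm_j(z')=0,\quad\text{where }\bar t_j:=\bigl(t_j/s^{\lambda(\wt\phi-\wt m_j)}\bigr)(0).
$$
This equation defines a fibre of the miniversal deformation of $\phi$. Such a fibre is a normal irreducible surface with Du Val singularities, and their Milnor numbers are smaller than that of $\phi$ unless all $\bar t_j$ vanish (cf.~\cite{Slodowy}). By dimension there is no further relation, so $S'$ is good. If all $\bar t_j$ vanish, then some $v(z_i')$ is zero, and the centre of $v$ is not the singular point. Hence, after finitely many steps, either we are done or the centre is a smooth point $y$ of the special fibre.

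In the latter case, replace $S$ by $S[\mathfrak m_y/s]$. This is a good model whose special fibre is a plane. The step lowers the discrepancy of $v$, a nonnegative integer, by two. So it can be repeated only finitely often.
\end{proof}

For $0\ne e\in A$, a {\it frame} of $A_e$ consists of the following data: a normal affine variety $Z$ with $\tau\in\OO(Z)\subset A_e$; a normal $\Q$-factorial closed surface $F'\subset Z$; a finite set $\Sigma\subset F'$; a projective morphism $\pi:P\to Z\sm\Sigma$, where $P$ is normal with function field $K$; and a prime divisor $F\subset P$. We require:

\smallskip

\nd (F1) The prime divisors of $P\sm F$ correspond to the primes of $A_e$.

\nd (F2) $F$ is $\Q$-Cartier and $\pi$-ample, $\pi$ maps $F$ isomorphically onto $F'\sm\Sigma$, and all the sheaves $\OO_P(mF)$, $m\in\Z$, are Cohen--Macaulay.

\nd (F3) The first cohomology groups of $\OO_P(-F)$ and $\omega_P(F)$ vanish on the inverse image of every affine open subset of $Z$.

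\begin{prop}\label{prop:frame}
Assume $(\dag)$. The elements $e\in A$ for which $A_e$ is finitely generated or has a frame generate the unit ideal.
\end{prop}

\begin{proof}
We may assume that $d>0$. If $d=2$, then $W_\kappa=\PP^1_\kappa$, and $D_\kappa$ is a rational point. So $A_c=R_c[z]$ for some $z$ and $0\ne c\in R$. We set $e:=1$ and $Z=F':=\Spec R$. Over $\Spec R_c$, let $P$ be the product with $\PP^1$, and $F$ the divisor $z=\infty$. Each component $\Gamma$ of $\{c=0\}$ has exactly one prime of $A$ over it. Denote its valuation by $v_\Gamma$.

If $d=1$, then by translating $p$ it suffices to find a suitable $e\in\C[p]$ with $e(0)\ne0$. Take $S$ as in Lemma~\ref{lem:good}. It has rational singularities, by Elkik's theorem~\cite{Elkik} along $s=0$ and by Proposition~\ref{prop:mmp}~(ii) elsewhere. Spread out $S^{\mu_N}$ to an affine threefold $Z$ with $\OO(Z)\subset A_e$ and $\OO(Z)_p=A_{ep}$. Let $F'$ be the reduced fibre $p=0$. Then $Z$ has rational singularities, and $F'=\Spec(S/sS)^{\mu_N}$ has quotient singularities. The ideal of $F'$ is Cohen--Macaulay, since $(sS)^{\mu_N}$ is a direct summand of $sS$. If the centre of $v$ is $F'$, then $A_e=\OO(Z)$. Otherwise it is a curve $\Gamma\subset F'$. In this case we set $v_\Gamma:=v|_K$, and take $(P,F)=(Z,F')$ away from $\Gamma$.

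In both cases, we extend $P$ over the local ring $\OO_{Z,\Gamma}$ as follows. Take a regular projective model on which $v_\Gamma$ is a component of the closed fibre. This is a two-dimensional scheme with $H^1(\OO)=0$. By~\cite[Thm.~27.1 and Prop.~17.1]{Lipman}, the other components can be contracted, and the result is projective and $\Q$-factorial with $H^1(\OO)=0$. The closure of $F$ meets the irreducible closed fibre, so it is relatively ample. It maps isomorphically to $F'$, since $F'$ is normal.

Spreading out, we get (F1), (F2) and $R\pi_*\OO_P=\OO_Z$ outside a finite set $\Sigma$. It follows that $R\pi_*\OO_P(-F)$ is the restriction of the ideal sheaf $\mathcal I$ of $F'$. If $d=2$, then $\mathcal I=0$, and $R\pi_*\omega_P(F)=0$ by Grothendieck duality. If $d=1$, duality gives $R\pi_*\omega_P(F)=\mathcal Hom(\mathcal I,\omega_Z)$. This sheaf and $\mathcal I$ have depth three at the points of $\Sigma$. In either case (F3) holds.
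\end{proof}

\section{Periods and finite generation}\label{sect:per}

We now prove Theorem~\ref{thm:key}. By Proposition~\ref{prop:frame}, it suffices to treat a ring $A_e$ with a frame. The question is local on $Z$, and $P\sm F$ is affine over $Z\sm\Sigma$. So we fix $o\in\Sigma$, and shrink $Z$ around $o$ by replacing $e$ with a multiple. We may then assume that $\Sigma=\{o\}$, and that $o$ is the only common zero on $F'$ of two functions $s_1,s_2\in\OO(Z)$. Note that $e$ is a unit on $Z$ in the frames constructed above, and remains so.

\begin{lem}\label{lem:monic}
After shrinking $Z$, there exist $N\ge1$ and a section $w$ of the invertible sheaf $\OO_P(NF)$ which has no zero on $F$.
\end{lem}

Granting this, the morphism $(\pi,w):P\to(Z\sm\{o\})\times\PP^1$ is finite, because $F$ is $\pi$-ample. Let $Y$ be the normalization of $\Spec\OO(Z)[w]$ in $K$. Then $P\sm F$ is the complement in $Y$ of the fibre over $o$, and this fibre has dimension at most one. By (F1), we get $A_e=\OO(P\sm F)=\OO(Y)$. Hence Theorem~\ref{thm:key} follows from the lemma.

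\begin{proof}[Proof of Lemma~\ref{lem:monic}]
Since $F'$ is $\Q$-factorial, we may assume that $NF$ is Cartier, $\OO_P(NF)|_F$ is trivial, and $R^1\pi_*\OO_P((N-1)F)=0$. For $i=1,2$, a fixed trivializing section lifts to a section $w_i$ of $\OO_P(NF)$ over $\{s_i\ne0\}$. Then $w_1/w_2=1$ on $F\cap\{s_1s_2\ne0\}$, and $\ell:=\log(w_1/w_2)$ is defined near this set. Put
$$
\mathcal M:=\OO_P(-F)/\OO_P(-(N+1)F),\qquad
\mathcal M':=\omega_P((N+1)F)/\omega_P(F).
$$
The truncation of $\ell$ is an algebraic \v Cech cocycle, with class $\xi\in H^1(F,\mathcal M)$.

It suffices to show that $\xi=0$. Indeed, if $\ell=\phi_1-\phi_2$ in $\mathcal M$, then the $w_i\exp(-\phi_i)$ glue to a section of $\OO_P(NF)/\OO_P(-F)$. By (F3), this lifts to the required $w$.

We first express the vanishing of $\xi$ by residues. Let $M$ and $M'$ be the modules of global sections of $\mathcal M$ and $\mathcal M'$. Both sheaves are Cohen--Macaulay with support $F\simeq F'\sm\{o\}$. Hence $M$ and $M'$ are finite $\OO(Z)$-modules of depth two at $o$. Their completions $\widehat M$ and $\widehat M'$ at $o$ are thus free over $\C[[s_1,s_2]]$.

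Let $h$ and $\eta$ be sections of $\mathcal M$ and $\mathcal M'$. For small general $s\in\C^2$, consider the $1$-form $h\eta/(ds_1\wedge ds_2)$ on the curve $\{(s_1,s_2)=s\}$. Let $\langle h,\eta\rangle(s)$ be the sum of its residues at the points of $F$ near $o$. This pairing is holomorphic and perfect over a punctured ball in $\C^2$. Indeed, $(s_1,s_2,1/w_i)$ is a finite map near each of these points with $s_i\ne0$, and the pairing is trace duality for this map, followed by the residue in the third variable. Since the modules are free, the pairing is also perfect at the origin. Now $H^1(F,\mathcal M)=\widehat M_{s_1s_2}/(\widehat M_{s_1}+\widehat M_{s_2})$, and $M'$ is dense in $\widehat M'$. Therefore $\xi=0$ if
\begin{equation}\label{eq:res}
\text{the coefficient of $(s_1s_2)^{-1}$ in $\langle\ell,\eta\rangle$ is zero for all $\eta\in M'$.}
\end{equation}
By (F3), each $\eta\in M'$ lifts to a section of $\omega_P((N+1)F)$, again denoted by $\eta$. By (F1), we have $\eta=\eta_0/e^j$ with $\eta_0$ regular on $U$.

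Next we show that the coefficient in (\ref{eq:res}) is a period. Let $\chi$ be a smooth function of $|s_2/s_1|$ which is $0$ near $s_2=0$ and $1$ near $s_1=0$. Set $\psi:=w_1\exp(-\chi\ell)$, which means $w_1$ near $s_2=0$ and $w_2$ near $s_1=0$. For small $\epsilon$, the function $1/\psi$ is defined near the compact link $F\cap\{\|s\|=\epsilon\}$ of $o$, and vanishes exactly on $F$.

The varieties $P\sm F$ and $U$ have a common open subset whose complement in $P\sm F$ has dimension at most one. The closure of this complement meets $F$ in a finite set. Hence, for general $0<\delta\ll\epsilon\ll1$, the equations
$$
\|s\|=\epsilon,\qquad|1/\psi|=\delta
$$
define, near the link, a compact oriented $4$-manifold $\Xi\subset U$. It lies over an arbitrarily small neighbourhood of $o$. By $(\ddag)$, every regular $3$-form on $U$ is then exact on $\Xi$. Moreover, $1/e$ is a uniform limit on $\Xi$ of polynomials in $e$. Since $d\psi/\psi$ is closed, we obtain
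$$
\int_\Xi\frac{d\psi}{\psi}\wedge\eta=0.
$$
On the other hand, the product of $\eta$ with a holomorphic $1$-form is zero. So the integrand equals $-\ell\,d\chi\wedge\eta$. A general fibre of $s:\Xi\to\{\|s\|=\epsilon\}$ bounds a neighbourhood of the points at which the residues were taken. Integrating along these fibres, we get
$$
0=\int_{\|s\|=\epsilon}d\chi\wedge\langle\ell,\eta\rangle\,ds_1\wedge ds_2
=\pm\int_{|s_1|=|s_2|=\epsilon/\sqrt2}\langle\ell,\eta\rangle\,ds_1\wedge ds_2 .
$$
This proves (\ref{eq:res}).
\end{proof}

\section{Exactness of $3$-forms}\label{sect:exact}

Cohomology is taken with complex coefficients. We freely delete subvarieties of codimension at least two. On a complex manifold, this does not change $H^1$ or $H^2$, and is injective on $H^3$.

For a function field $E$, let $H^i(E)$ be the direct limit of $H^i(Y)$ over the smooth models $Y$ of $E$. For $g\in E^*$, let $[g]\in H^1(E)$ be the class of $dg/(2\pi ig)$. An extension of function fields induces an injection on $H^i$, as one sees by restricting to a multisection. For a finite Galois extension, the image consists of the invariant classes. If $Y$ is a smooth model of $E$, we have the Gysin sequence
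\begin{equation}\label{eq:gysin}
H^2(Y)\to H^2(E)\xrightarrow{(\partial_q)}\bigoplus_qH^1(\C(q))\xrightarrow{\gamma}H^3(Y)\to H^3(E).
\end{equation}
Here $q$ runs over the prime divisors of $Y$, and $H^3(Y)$ means the limit under the above deletions.

\begin{lem}\label{lem:theta}
Let $\eta$ be a regular $3$-form on $U$. Then $[\eta]=\gamma((\zeta_q)_q)$ for some classes $\zeta_q$. Moreover, there are a dense open set $U_0\subset U$ and $\theta\in H^2(f^{-1}(U_0))$ such that $\partial_Q\theta=\zeta_q$ for every $q$ and $Q=f^*q$.
\end{lem}

\begin{proof}
The form $f^*\eta$ extends to a closed polynomial form on $X$, so it is exact. Hence $[\eta]$ vanishes in $H^3(K)$, which gives the $\zeta_q$. Their pull-backs lie in the kernel of $\gamma$ on $X$. So they are the residues of some $\theta\in H^2(\C(X))$ having no other residue.
\end{proof}

If $\theta$ lies in $H^2(K)$, then $\zeta_q=\partial_q\theta$ for all $q$, and so $[\eta]=0$.

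\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
A factor of a nonzero element of $A$ is a unit on $\Phi$. It is constant there, since $H^1(\Phi)=0$. Hence $A$ is factorially closed.

Shrink $U_0$ so that $f$ is a topological fibration over it. Then $R^1f_*\C=0$. Divisors on a very general fibre spread out over a finite Galois cover of $U_0$, after further shrinking. By averaging, every global section of $R^2f_*\C$ is therefore a linear combination of classes of divisors on $f^{-1}(U_0)\subset X$. These classes are zero. By the Leray spectral sequence, $H^2(U_0)\to H^2(f^{-1}(U_0))$ is surjective. Thus every regular $3$-form on $U$ is exact, and Theorem~\ref{thm:key} applies with $\tau=0$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:twist}. Let $\tU$ and $\tX$ be the smooth loci of the normalizations of $U$ in $\tK$ and of $X$ in $\tK(u)$. The covering involution $\iota$ commutes with $\sigma$ and inverts $t$. Hence $\iota(u)\in\tK^*u^{-1}$. In codimension one, we have $\tX=X\times_U\tU$, and $\tX\to\tU$ is smooth. If a prime divisor $Q$ of $\tX$ lies over a prime divisor $q$ of $\tU$ with local equation $y$, we can thus write
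\begin{equation}\label{eq:u}
u=y^{m(Q)}u',\quad\text{where $u'$ is a unit at $Q$.}
\end{equation}
Along every other prime divisor, $u$ is a unit. Note also that $t$ is a unit on $\tU$.

\begin{proof}[Proof of $(\dag)$]
Suppose that $(\dag)$ fails. The general fibres of $t$ on $\tU$ are those of $\tau$ on $U$. By (b), there is a nonzero regular logarithmic $j$-canonical form $\Omega$ on $\tU$. Multiplying it by its conjugate, we may assume that it is $\iota$-invariant and $j$ is even. Then $\Omega\otimes(du/u)^{\otimes j}$ is an invariant logarithmic $j$-canonical form on $\tX$.

By (\ref{eq:u}), $du/u$ is a regular section of $\omega_{\tX/\tU}$ in codimension one. It is anti-invariant, while $\omega_{\tX/\tU}$ is pulled back from $X$. So it vanishes along the ramification divisor of $\tX\to X$. Thus $\Omega\otimes(du/u)^{\otimes j}$ vanishes there to order at least $j$, and descends to a regular form on $X$. This contradicts (a).
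\end{proof}

\begin{proof}[Proof of $(\ddag)$]
Let $\C[p]$ be the algebraic closure of $\C[\tau]$ in $A$, and $C$ the normalization of the $p$-line in $\C(p,t)$. Then $\tU\to C$ has connected general fibres. Call a prime divisor of $\tU$ {\it horizontal} if it dominates $C$, and {\it vertical} otherwise.

Take $\eta$ and $\theta$ as in Lemma~\ref{lem:theta}, and pull them back to $\tU$ and $\tX$. We again have $[\eta]=\gamma((\zeta_q)_q)$, where $q$ now runs over the prime divisors of $\tU$, and $\partial_Q\theta=\zeta_q$ for {\it every} $Q$ over $q$. By the K\"unneth formula,
$$
\theta=\theta_1+[u]\alpha,\quad\text{where }\theta_1\in H^2(\tK),\ \alpha\in H^1(\tK)\text{ and }\iota\alpha=-\alpha .
$$
If $\alpha=0$, then $\eta$ is exact. So assume that $\alpha\ne0$.

\smallskip

\nd{\it Step 1: $\alpha$ lies in $H^1(\C(C))$.}
Let $Q$ lie over a horizontal $q$. Some power $\sigma^j$ with $j>0$ preserves $Q$. It fixes $\C(q)$ and multiplies $u'|_Q$ by the nonconstant function $t^j$. Hence $u'|_Q$ is transcendental over $\C(q)$, and its class does not lie in $H^1(\C(q))$. Since
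$\zeta_q=\partial_q(\theta_1+m(Q)[y]\alpha)-(\partial_q\alpha)[u'|_Q]$,
we get
\begin{equation}\label{eq:zeta}
\partial_q\alpha=0\quad\text{and}\quad\zeta_q=\partial_q\theta_1+m(Q)\,\alpha|_q .
\end{equation}
Thus $\alpha$ lies in $H^1(\tU^0)$, where $\tU^0$ is the inverse image of a dense $\iota$-stable open subset of $C$.

By~\cite{Deligne}, the anti-invariant part of $H^1(\tU^0)$ is spanned by anti-invariant regular logarithmic $1$-forms and their complex conjugates, and such forms are closed. Let $\beta$ be one of them. Since $t$ is a unit which is constant on each vertical divisor, $\beta\wedge dt/t$ is regular on all of $\tU$. It is invariant, so it descends to $U$ and vanishes by (a). Hence $\beta=h\,dt$ with $dh\wedge dt=0$, that is, with $h\in\C(C)$. This proves Step~1.

\smallskip

In particular, $\alpha|_q\ne0$ for horizontal $q$. By (\ref{eq:zeta}), the number $m(q):=m(Q)$ depends only on $q$. Set $\mathcal D:=\sum m(q)q$, summed over the horizontal $q$. After shrinking $\tU^0$, we have
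\begin{equation}\label{eq:cup}
[\eta]=[\mathcal D]\,\alpha\quad\text{in }H^3(\tU^0).
\end{equation}

\nd{\it Step 2: $[\mathcal D]$ is nonzero on a general fibre of $\tU\to C$.}
Suppose not. Take a thin sector of $\C^*$ over which $t$ is a trivial fibration. Then $[\mathcal D]$ vanishes over this sector, while $[t]$ is represented by a form supported over it. Hence $[\mathcal D][t]=0$ in $H^3(\tU)$. By (\ref{eq:gysin}), some $\theta'\in H^2(\tK)$ has residue $m(q)[t]$ at each horizontal $q$, and no other residue.

As $t$ is constant on vertical divisors, $\theta'':=[u][t]-\theta'$ has no residue on $\tX$. Then $\theta''+\iota\theta''$ comes from $H^2(X)=0$. But it is congruent to $2[u][t]\ne0$ modulo $H^2(\tK)$, a contradiction.

\smallskip

\nd{\it Step 3: $\alpha$ has no residue at any point $c\in C$.}
This is clear if $\iota(c)=c$. Otherwise, $p$ is a local coordinate at $c$. By $(\dag)$, a very general fibre has no regular logarithmic $2$-form. Its $H^2$ is therefore pure of type $(1,1)$, and has finite monodromy. By Step~2, some $2$-cycle in a fibre pairs nontrivially with $\mathcal D$. Transporting a multiple of it several times around a small circle about $c$, we get a $3$-cycle $\Gamma$ in $\tU^0$. By (\ref{eq:cup}), $\int_\Gamma\eta$ is a nonzero multiple of the residue of $\alpha$ at $c$.

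We show that this integral vanishes. Since $u'|_Q$ is transcendental over $\C(q)$ for horizontal $q$, we have $B\subset\bigoplus_{j\in\Z}H^0(\tU^0,j\mathcal D)u^j$. So the principal $\C^*$-bundle $\Spec\bigoplus_j\OO(j\mathcal D)u^j$ over $\tU^0$ maps to $X$. Its circle bundle over $\Gamma$ is a $4$-cycle $\widehat\Gamma$, and
$$
\int_{\widehat\Gamma}\eta\wedge\frac{du}{u}=\pm2\pi i\int_\Gamma\eta .
$$
Choose an anti-invariant $g\in\OO(C)$ with $g(c)\ne0$. Then $\Theta:=g\,\eta\wedge du/u$ is invariant and regular on $\tX$, so it is a polynomial $4$-form on $X$. Near $c$, the function $1/g$ is a uniform limit of polynomials in $p$. All the forms $p^j\Theta$ are exact on $X$. Hence the left-hand side is zero, which proves Step~3.

\smallskip

Thus $\alpha\in H^1(C)$. For vertical $q$, we then have $\partial_q\alpha=0$ and $\alpha|_q=0$, so $\zeta_q=\partial_q\theta_1$. Hence (\ref{eq:cup}) holds on all of $\tU$. The inverse image in $C$ of a small disc $\Delta$ in the $\tau$-line is a disjoint union of discs, where $\alpha$ vanishes. Therefore $\eta$ is exact on the part of $\tU$ over $\Delta$. By transfer, it is exact on $\tau^{-1}(\Delta)\subset U$. The choice of $\Delta$ does not depend on $\eta$.
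\end{proof}

\section{Invariant rings in four variables}\label{sect:four}

We prove the `only if' part of Theorem~\ref{thm:main}. By the theorems of Zariski and Noether, only the case $(n,r)=(4,3)$ remains.

The invariants of bounded degree are cut out by finitely many elements of $G$. So we may assume that $G$ is countable, and hence defined over a countable field. Taking invariants commutes with field extension, and finite generation is not affected by it. Thus we may assume that $k=\C$.

Let $K$ be the algebraic closure of $Q(B^G)$ in $Q(B)$, and set $A:=K\cap B$. Since $B$ is normal, we have $Q(A)=K$. The group $G$ acts on $A$ through a finite quotient, with invariant ring $B^G$. So it suffices to show that $A$ is finitely generated, and we may assume that $G$ acts trivially on $K$.

Now $\Spec(B\otimes_AK)$ is a smooth, geometrically connected affine curve, and the infinite group $G$ acts faithfully on it. Geometrically, it is therefore a line or a once-punctured line. In the first case, Theorem~\ref{thm:fibre} applies.

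In the second case, let $\tK$ be the field of definition of the two points at infinity. Then $[\tK:K]\le2$ and $B\otimes_A\tK=\tK[u^{\pm1}]$. Passing to a subgroup of index at most two, we have $\sigma(u)=t_\sigma u$ with $t_\sigma\in\tK^*$ for all $\sigma\in G$.

We claim that $t:=t_\sigma$ and $t^{-1}$ are integral over $B$. We may assume that $t$ is not a root of unity. Take $b=\sum b_ju^j\in B$ with $b_l\ne0$ for some $l\ne0$. By interpolation, $b_lu^l=\sum_ic_i\sigma^i(b)$ for finitely many $c_i\in\tK$. Applying $\sigma^j$, we see that $t^{jl}b_lu^l$ lies in the finite $B$-module $\sum c_iB$ for all $j\in\Z$. This proves the claim.

If $\tK=K$, then each $t_\sigma$ is a unit of $B$, so $G$ is an infinite subgroup of $\C^*$. Then $B$ is a graded subring of $K[u^{\pm1}]$. Its part of degree zero is $A$, which is thus finitely generated.

If $\tK\ne K$, then the involution $\iota$ of $\tK/K$ sends $u$ into $\tK^*u^{-1}$. Hence all units of $B\otimes_AK$ lie in $K$, and $A$ is factorially closed. Since $\iota$ commutes with $G$, we have $\iota(t_\sigma)=t_\sigma^{-1}$. Choose $\sigma$ with $t:=t_\sigma\ne\pm1$. Then $\tK=K(t)$, and $t+t^{-1}$ lies in $A\sm\C$ by the claim. By Theorems~\ref{thm:twist} and~\ref{thm:key}, $A$ is finitely generated. \qed

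\section{Examples and remarks}

\nd{\bf 6.1.} We prove the `if' part of Theorem~\ref{thm:main}, using a variant of the derivation in~\cite{DF5}. On $S:=k[x,s,t,u,v]$, consider
$$
D:=x^4\frac{\partial}{\partial s}+s\frac{\partial}{\partial t}+t\frac{\partial}{\partial u}+x^3\frac{\partial}{\partial v}.
$$
It is locally nilpotent, and homogeneous for the weights $(1,1,-2,-5,0)$. So $G:={\bf G}_a\rtimes{\bf G}_m$ acts on $S$, and $S^G$ is the part of weight zero of $\ker D$.

An element $h$ of weight zero has the form $\phi(v)+t\,h_1(x,s,v)$ modulo $(t^2,u)$. Setting $t=u=0$ in $Dh=0$ gives $x^3\phi'(v)+sh_1=0$, so $\phi$ is constant. Hence $S^G\subset k+(t,u)S$. If $S^G$ were finitely generated, its image in $S/(t,u)^3$ would be finite-dimensional.

We show that it is not, by the method of~\cite[Lem.~2.2]{Kuroda}. The elements
$$
a:=\frac{s^2-2x^4t}{x^2},\qquad b:=\frac{s^3-3x^4st+3x^8u}{x^3},\qquad z:=v-\frac sx
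$$
of $S_x$ are $G$-invariant, and
$$
\pi:=b^2-a^3=x^2(6s^3u-3s^2t^2-18x^4stu+8x^4t^3+9x^8u^2).
$$
We have $k[a^{\pm1},b]=k[a,b]+V$, where $V:=k[\pi,1/a]+b\,k[\pi,1/a]$. Hence we can choose $c_0=1,c_1,c_2,\ldots\in k[a,b]$ successively so that
$$
P_l(Z):=\sum_{j=0}^lc_j\frac{Z^{l-j}}{(l-j)!}\quad\text{satisfies}\quad P_l(-b/a)\in V\quad\text{for all }l .
$$
The local ring $S_{(x)}$ contains $\pi^2V$ and $z+b/a$. Since $P_l'=P_{l-1}$, expansion at $-b/a$ shows that $\pi^2P_l(z)$ lies in $S_{(x)}\cap S_x=S$. This is an invariant whose leading term in $v$ is $\pi^2v^l/l!$. As $\pi^2\notin(t,u)^3$, these invariants are linearly independent modulo $(t,u)^3$.

Therefore $S^G$ is not finitely generated, and neither is the graded ring $\ker D$. Their transcendence degrees are three and four. Now adjoin $n-5$ variables. For each of them, either leave it fixed or add its translations to the group. This gives all pairs $(n,r)$ with $n\ge5$ and $3\le r\le n-1$.

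\medskip

\nd{\bf 6.2.} Let a connected linear algebraic group $G$ without nontrivial characters act algebraically on $\C^n$, with $r=3$. Every $G$-stable hypersurface has an invariant equation, and $Q(B^G)=Q(B)^G$. By Rosenlicht's theorem, a general fibre $\Phi$ is then the union of an orbit $G/H$ and a subset of codimension at least two. Since $H^1(G)=H^2(G)=0$, we have $H^1(G/H)=0$, and $H^2(G/H)$ is spanned by the Chern classes of the line bundles attached to characters of $H$. Hence $B^G$ is finitely generated by Theorem~\ref{thm:fibre}. By \S6.1, the condition on characters cannot be dropped.

\medskip

\nd{\bf 6.3.} The automorphism (\ref{eq:twist}) fixes $\tau$ and
\begin{gather*}
a_1:=x_1^2-\tau x_1x_2+x_2^2,\qquad a_2:=x_3^2-\tau x_3x_4+x_4^2,\\
b:=2x_1x_3-\tau(x_1x_4+x_2x_3)+2x_2x_4 .
\end{gather*}
These satisfy $b^2-4a_1a_2=\tau^2(\tau^2-4)$. The map from $\C^4$ to this normal hypersurface has irreducible general fibres, and its image contains all points with $(a_1,a_2)\ne(0,0)$. So the four elements generate the invariant ring.

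The vanishing spheres of the quadrics $\tau={\rm const}$, over the circle $|\tau|=3$, form a $3$-cycle. The integral of the regular form $\tau\,d\tau\wedge da_1\wedge db/a_1$ over it is
$$
\pm4\pi i\oint\tau^2\sqrt{\tau^2-4}\,d\tau\ne0 .
$$
Thus regular $3$-forms on the quotient by a non-algebraic group need not be exact. This is why Theorem~\ref{thm:key} is needed with a nonconstant $\tau$.

\end{document}
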